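\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\e}{{\rm e}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}

\begin{document}

\title{On the local sum conjecture and the minimal exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The local sum conjecture of Denef and Sperber predicts that exponential sums
modulo $p^s$ near a critical point decay like $p^{-\alpha s}$, where $\alpha$
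is the minimal exponent of the phase. For general phases it is known only when
$\alpha\le 1$. We prove the estimate with $\frac23\alpha$ in place of $\alpha$
for every polynomial in any number of variables. The same exponent holds at
every individual prime, and this proves the strong monodromy conjecture in the
half-plane ${\rm Re}\,z>-\frac23\alpha$. The full conjecture remains open.
\end{abstract}

\maketitle

\section{Introduction}\label{introduction}

Let $\phi\in\Z[X_1,\dots,X_n]$ be a non-constant polynomial with a critical
point at the origin. The \emph{local sum conjecture} of Denef and Sperber
\cite{DS} concerns
\[
S_0(\phi,p^s)\ :=\ \frac1{p^{sn}}
\sum_{\substack{x\in[\Z/p^s\Z]^n\\ x\equiv0\ ({\rm mod}\ p)}}
e^{2\pi i\phi(x)/p^s}.
\]
It asserts that, for all primes outside a finite set and with $C$ independent
of $p$ and $s$,
\begin{equation}\label{DS-conjecture}
|S_0(\phi,p^s)|\ \le\ C\,s^{n-1}p^{-\alpha s}.
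\end{equation}
When the critical point is isolated, $\alpha$ is the complex oscillation index
\cite{AGV}. In general we take $\alpha=\alpha_0(\phi)$ to be Saito's
\emph{minimal exponent}, which extends that index and is the exponent now
expected; see \cite[Section 2]{CN}. The corresponding question for the complete
sum $S(\phi,p^s)$, taken over all $x$ modulo $p^s$, goes back to Igusa
\cite{Igusa}.

Estimates of this kind were first proved for phases that are nondegenerate with
respect to their Newton polyhedron \cite{DS,Cluckers,CaN}. Cluckers,
Musta\c t\u a and Nguyen \cite{CMN} treated all phases, with the log canonical
threshold $\min(\alpha,1)$ as the exponent. This settles \eqref{DS-conjecture}
when $\alpha\le1$, which is always the case in two variables. In that dimension
Fraser and Wright \cite{FW} gave an elementary proof based on adapted
coordinates.

In many variables $\alpha$ is typically large; for a nonsingular form of degree
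$d\ge2$ it equals $n/d$. Large exponents are also the ones needed in the circle
method, and much less is known about them. There are sharp results in three
variables \cite{NV} and for weighted homogeneous isolated singularities
\cite{NY}, and Nguyen \cite{Nguyen} proved a general bound in terms of the top
degree part of $\phi$. Cluckers and Musta\c t\u a \cite{ClM} showed that both
$\alpha$ and the rate of decay at large primes are at least $\lct(\phi,J^2)$,
where $J$ is the Jacobian ideal. They asked whether these two numbers are equal.
We know of no estimate in the literature, valid for all $\phi$, whose exponent
is shown to tend to infinity with $\alpha$.

We prove such an estimate. Write $\alpha_x(\phi)$ for the minimal exponent of
$\phi-\phi(x)$ at $x$. For a closed subscheme $W\subseteq\A^n_\Z$, let
$S_W(\phi,p^s)$ be the normalised sum over those $x$ whose reduction lies in
$W(\F_p)$. Thus $W=\{0\}$ gives $S_0$ and $W=\A^n_\Z$ gives $S$.

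\begin{theorem}\label{main}
Let $\phi\in\Z[X_1,\dots,X_n]$ be non-constant, and let $\alpha>0$ be a real
number with $\alpha\le\alpha_x(\phi)$ for all $x\in W(\C)$. There are a finite
set $\mathcal P$ of primes and a constant $C$ such that
\begin{equation}\label{main-estimate}
|S_W(u\phi,p^s)|\ \le\ C\,s^{n-1}p^{-\frac23\alpha s}
\end{equation}
for all $p\notin\mathcal P$, all $s\ge2$ and all integers $u$ prime to $p$.
\end{theorem}

This falls short of \eqref{DS-conjecture} by the factor $\frac23$, which we
have not been able to remove. It improves on \cite{CMN} whenever
$\alpha>\frac32$.

The proof also works at each of the excluded primes. Let $K$ be a finite
extension of $\Q_p$ with residue field of order $q$, let $\e$ be a nontrivial
additive character of $K$, and let $\psi$ be a locally constant function of
compact support on $K^n$. For a character $\chi$ of the units of the valuation
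ring, Igusa's zeta function is
\[
\mathcal Z_\psi(z,\chi)\ :=\ \int_{K^n}\psi(x)\,\chi({\rm ac}\,\phi(x))\,
|\phi(x)|^z\,dx .
\]

\begin{theorem}\label{every-prime}
Let $\phi\in K[X_1,\dots,X_n]$ be non-constant and let $\alpha>0$ be real.

(a) If $\alpha\le\alpha_x(\phi)$ for all $x$ in the support of $\psi$, then for
$|\lambda|\ge q$,
\[
\Bigl|\int_{K^n}\e(\lambda\phi(x))\psi(x)\,dx\Bigr|
\ \le\ C\,(\log|\lambda|)^{n-1}|\lambda|^{-\frac23\alpha}.
\]

(b) If $\alpha\le\alpha_x(\phi)$ for all zeros $x$ of $\phi$ in the support of
$\psi$, then the functions $(1-q^{-1-z})\mathcal Z_\psi(z,1)$ and
$\mathcal Z_\psi(z,\chi)$, $\chi\ne1$, are holomorphic for
${\rm Re}\,z>-\frac23\alpha$.
\end{theorem}

The strong monodromy conjecture \cite{Denef-report} predicts that the real part
of every pole of $\mathcal Z_\psi$ is a root of the Bernstein--Sato polynomial
of $\phi$. Since $-1$ is always a root, part (b) proves this for all poles in
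the half-plane ${\rm Re}\,z>-\frac23\alpha$, at every prime.

We record two consequences. The first says that the local estimate is stable
under perturbation of the phase.

\begin{corollary}\label{stability}
Let $\phi\in\Z[X_1,\dots,X_n]$ be non-constant with $\nabla\phi(0)=0$, and let
$\alpha=\alpha_0(\phi)$. Given $d\ge1$ and $\varepsilon>0$, there are a finite
set $\mathcal P$ and a constant $C$ such that
\[
|S_0(\phi+pg,p^s)|\ \le\ C\,p^{-(\frac23\alpha-\varepsilon)s}
\]
for all $p\notin\mathcal P$, $s\ge2$ and $g\in\Z_p[X_1,\dots,X_n]$ of degree at
most $d$.
\end{corollary}

\begin{corollary}\label{forms}
Let $\phi$ be a nonzero integral form of degree at least $2$, and let
$\alpha=\alpha_0(\phi)$. For every $\varepsilon>0$, every modulus $N$ and every
$u$ prime to $N$,
\[
|S(u\phi,N)|\ \le\ C_{\phi,\varepsilon}\,N^{-\frac23\alpha+\varepsilon}.
\]
In particular the singular series of $\phi$ converges absolutely if $\alpha>3$.
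\end{corollary}

The proof has an elementary half and a geometric half. On a ball of radius
$p^{-s/3}$ the phase is quadratic. The sum is therefore carried by the
$p^{-s/3}$-neighbourhood of the set where $|\nabla\phi|\le p^{-2s/3}$. This
reduction is classical in the treatment of cube-full moduli; compare \cite{HB}.
Our main effort goes into a sharp bound for the measure of that neighbourhood.

The bound rests on the following principle, made precise in Proposition
\ref{polydisc}. If a small perturbation of $\phi$ varies by at most $\rho$ on a
polydisc, however curved, and has a critical point there, then the polydisc has
volume at most $\rho^\alpha$. For $\phi$ itself and coordinate polydiscs this is
due to Chen, Dirks and Musta\c t\u a \cite[Proposition 2.1]{CDM}. We derive the
general case from a vanishing theorem of Chen and Musta\c t\u a \cite{ChM}.

\subsection*{Notation}
We write $A\lesssim B$ for $A\le CB$. The constant may depend on the fixed data
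of the statement being proved, but never on $s$, nor on $p$ when $p$ is allowed
to vary. We put $t_+=\max(t,0)$. Haar measure of a set $E$ is denoted $|E|$.

\section{Outline of the paper}\label{outline}

Section \ref{definitions} collects the facts about minimal exponents and
valuations that we use. In Section \ref{reduction} we state a basic bound for
neighbourhoods of the nearly critical set, and we deduce from it all the results
above. Section \ref{proof-basic} reduces the basic bound to an inequality between
the log discrepancy of a valuation and the minors of the Hessian of $\phi$.

The rest of the paper takes place over $\C$. In Section \ref{proof-hessian} we
prove that inequality by attaching a polydisc to each valuation. The volume bound
for polydiscs is proved in Section \ref{koszul}, using the Koszul complex of the
differential of the phase.

\section{Definitions and preliminaries}\label{definitions}

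\subsection*{The minimal exponent}
Let $f$ be a non-constant regular function on a smooth irreducible complex
variety, and let $b(z)$ be the local Bernstein--Sato polynomial of $f-f(x)$ at
$x$. Then $\alpha_x(f)$ is the negative of the largest root of $b(z)/(z+1)$
\cite{Saito}. It is a positive rational number if $x$ is a critical point, and
$\infty$ otherwise. It depends only on the analytic germ of $f$. Over a $p$-adic
field we define it through an embedding into $\C$. We need the following
properties; see \cite{MP} for the first two and \cite[Theorem 2.2]{MSS} for the
third.

\begin{itemize}
\item[(M1)] We have $\min(\alpha_x(f),1)=\lct_x(f-f(x))$, and
$\alpha_y(f)\ge\alpha_x(f)$ for all $y$ in a Zariski neighbourhood of $x$.
\item[(M2)] If $f$ is non-constant on a smooth subvariety $T$ through $x$, then
$\alpha_x(f)\ge\alpha_x(f|_T)$.
\item[(M3)] The minimal exponent of $f(x)+g(y)$ at $(x,y)$ is
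$\alpha_x(f)+\alpha_y(g)$.
\end{itemize}

The Hodge theory we need is contained in the next statement, which combines
Theorem 1.1 and Corollary 1.3 of \cite{ChM}.

\begin{theorem}[Chen--Musta\c t\u a]\label{ChM-theorem}
Let $Z=\{f=0\}$ be a reduced hypersurface in a smooth variety $X$. Let
$\pi:Y\to X$ be a log resolution of $(X,Z)$ which is an isomorphism over
$X\setminus Z$, and put $D=\pi^*Z$ and $E=D_{\rm red}$. Suppose that
$\alpha_x(f)>k+\beta$ for all $x\in Z$, where $k\ge1$ is an integer and
$\beta\in(0,1)$ is rational. Then $Z_{\rm sing}$ has codimension at least $2k$
in $Z$, and
\[
R^m\pi_*\bigl(\Omega^i_Y(\log E)(\lfloor\beta D\rfloor)\bigr)=0
\qquad\text{for all } m\ge1 \text{ and } 0\le i\le k .
\]
\end{theorem}

\subsection*{Valuations and the Hessian}
Let $h:Y\to\C^n$ be a birational morphism with $Y$ smooth, and let $P\subset Y$
be a prime divisor. A \emph{divisorial valuation} is one of the form
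$v=m\cdot\ord_P$, with $m$ a positive integer. Its \emph{centre} is the closure
of $h(P)$, and its \emph{log discrepancy} is $A(v)=m(1+\ord_P{\rm Jac}\,h)$.

Suppose that $E_i$, $i\in I$, are components of a simple normal crossing divisor
on $Y$ containing the exceptional locus, and fix a component of their
intersection. For positive integers $l_i$, the monomial valuation with weights
$l_i$ along that component is divisorial. Its centre is the closure of the image
of the component, and its log discrepancy is $\sum l_iA(\ord_{E_i})$.

We write $J$ for the ideal generated by the partial derivatives of $\phi$, and
$H$ for its Hessian matrix. For $1\le r\le n$, $M_r$ is the ideal generated by
the $r\times r$ minors of $H$, and $M_0=(1)$. At a $p$-adic point $x$, the
largest absolute value of these minors is denoted $\|M_r(x)\|$.

\subsection*{Algebraic germs}
A holomorphic germ is \emph{algebraic} if it is algebraic over the field of
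rational functions. Equivalently, it is a regular function on an \'etale
neighbourhood of the point. Such germs are closed under differentiation,
composition and inversion of coordinate changes.

\subsection*{The sums as oscillatory integrals}
Let $\cO$ be the valuation ring of $K$ and $\varpi$ a uniformiser, and normalise
Haar measure by $|\cO^n|=1$. After rescaling $\lambda$ we may assume that $\e$ is
trivial on $\cO$ but not on $\varpi^{-1}\cO$. For $K=\Q_p$ and the standard
character,
\[
S_W(u\phi,p^s)\ =\ \int_{\Omega_W}\e(up^{-s}\phi(x))\,dx,\qquad
\Omega_W:=\{x\in\Z_p^n:\ \bar x\in W(\F_p)\}.
\]

\section{A reduction of the main results to a basic bound}\label{reduction}

We work simultaneously in a uniform setting and at a fixed field.
\begin{itemize}
\item[(U)] $\phi$, $W$ and $\alpha$ are as in Theorem \ref{main}, $K=\Q_p$ with
$p$ outside a suitable finite set, and $\Omega=\Omega_W$.
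\item[(F)] $K$ is fixed, $\phi\in\cO[X_1,\dots,X_n]$ is non-constant,
$\Omega=\cO^n$, and $0<\alpha\le\alpha_x(\phi)$ for all $x\in\cO^n$.
\end{itemize}
For positive integers $a$ and $j$, set
\[
\cC_j\ :=\ \{x\in\Omega:\ \nabla\phi(x)\equiv0\bmod\varpi^j\},\qquad
\cN_{a,j}\ :=\ \cC_j+\varpi^a\cO^n .
\]
The following is our basic bound. Its proof occupies the later sections.

\begin{theorem}\label{basic}
In both settings, whenever $1\le a\le j\le2a$,
\[
|\cN_{a,j}|\ \lesssim\ j^{\,n-1}q^{-\alpha\min(2a,\,j+1)} .
\]
\end{theorem}

The exponent is sharp. For $\phi=X_1^2+\dots+X_n^2$ and $p$ odd we have
$\alpha=n/2$ and $|\cN_{a,2a}|=q^{-na}$. The factor $\frac23$ is lost in the next
step, where we ignore all cancellation inside $\cN_{a,j}$.

For $s\ge2$ put $a=\lceil s/3\rceil$ and $j=s-a$. Then
\begin{equation}\label{parameters}
1\le a\le j\le2a,\qquad \min(2a,j+1)\ \ge\ \tfrac23s .
\end{equation}

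\begin{lemma}\label{gauss}
Let $c=\ord 2$, and suppose that $a>c$ and $j>2c$. If $\ord\lambda=-s$, then
\[
\Bigl|\int_\Omega\e(\lambda\phi(x))\,dx\Bigr|\ \le\ |\cN_{a-c,\,j-2c}| .
\]
\end{lemma}

\begin{proof}
Split $\Omega$ into balls $x_0+\varpi^a\cO^n$, and consider one on which the
integral does not vanish. Put $H=H(x_0)$ and
$\Lambda=\{w\in\cO^n:Hw\equiv0\bmod\varpi^{j-a}\}$. Since $3a\ge s$, Taylor's
formula gives
\[
\phi(x_0+\varpi^a(y+2w))-\phi(x_0+\varpi^ay)\ \equiv\
2\varpi^a\,\nabla\phi(x_0)\cdot w \pmod{\varpi^s}
\]
for $y\in\cO^n$ and $w\in\Lambda$. Translation by $2\varpi^aw$ thus multiplies
the integral over the ball by $\e(2\lambda\varpi^a\nabla\phi(x_0)\cdot w)$, so
this factor equals $1$ for all $w\in\Lambda$.

As $H$ is symmetric, the lattice dual to $\Lambda$ is
$\cO^n+\varpi^{a-j}H\cO^n$. Hence
$2\nabla\phi(x_0)+\varpi^aHy\in\varpi^j\cO^n$ for some $y\in\cO^n$. The point
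$x_1=x_0+\frac12\varpi^ay$ lies in $\Omega$, and
\[
\ord\nabla\phi(x_1)\ \ge\ \min(j-c,\,2a-2c)\ \ge\ j-2c .
\]
So the ball is contained in $\cN_{a-c,\,j-2c}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Include $2$ in $\mathcal P$, so that $c=0$. Combine Lemma \ref{gauss}, Theorem
\ref{basic} and \eqref{parameters}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{every-prime}]
(a) The function $\psi$ is a finite linear combination of indicator functions of
balls in its support. An affine change of variables and a rescaling of $\phi$
therefore put us in setting (F). For large $s$ the pair $(a-c,j-2c)$ satisfies
the hypothesis of Theorem \ref{basic}, and
$\min(2a-2c,\,j-2c+1)\ge\frac23s-2c$. Now apply Lemma \ref{gauss}. Bounded values
of $s$ are absorbed in the constant.

(b) Multiplying $\psi$ by the indicator function of $\{|\phi|\le\delta\}$ changes
$\mathcal Z_\psi$ by an entire function. Since $\phi$ has finitely many critical
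values, a small $\delta$ puts us in the situation of (a). The coefficient of
$q^{-mz}$ in the function under consideration is
$\int\psi(x)\,g(\varpi^{-m}\phi(x))\,dx$, where
\[
g=\chi\mathbf 1_{\cO^\times}\ \text{ if }\chi\ne1,\qquad
g=\mathbf 1_{\cO^\times}-q^{-1}\mathbf 1_{\varpi^{-1}\cO^\times}
\ \text{ if }\chi=1 .
\]
In both cases $\int g=0$, so the Fourier transform of $g$ has compact support in
$K\setminus\{0\}$. By Fourier inversion and (a), the coefficient is
$O(m^{n-1}q^{-\frac23\alpha m})$ as $m\to\infty$. The series therefore converges
for ${\rm Re}\,z>-\frac23\alpha$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{stability}]
We use the standard device of bounding a supremum by a high moment. Let
$\phi_w=\phi+\sum_{|\gamma|\le d}w_\gamma X^\gamma$, a family with $l$ parameters
$w_\gamma$, and put
\[
F(x_1,x_1',\dots,x_L,x_L',w)\ =\ \sum_{i=1}^L\bigl(\phi_w(x_i)-\phi_w(x_i')\bigr).
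\]
Restricting to $w=0$ and using (M2) and (M3), we get $\alpha_0(F)\ge2L\alpha$.
The sum $S_0(\phi_w,p^s)$ depends only on $w$ modulo $p^s$. Hence, for each
$w_0\in(p\Z_p)^l$,
\[
p^{-sl}\,|S_0(\phi_{w_0},p^s)|^{2L}\ \le\
\int_{(p\Z_p)^l}|S_0(\phi_w,p^s)|^{2L}\,dw\ =\ S_0(F,p^s).
\]
Apply Theorem \ref{main} to $F$, with $L$ so large that $l/L<\varepsilon$. The
power of $s$ is absorbed by $p^{\varepsilon s/2}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{forms}]
By homogeneity and (M1), $\alpha_x(\phi)\ge\alpha$ for all $x$. Let $\kappa$ be
the codimension of the critical locus. Then $\kappa\ge2\alpha$; this is known
\cite{MP}, and it also follows from Theorem \ref{hessian} below, applied with
$r=0$ to the order of vanishing along a component of that locus. Katz
\cite[Theorem 4]{Katz} proved that $|S(u\phi,p)|\lesssim p^{-\kappa/2}$ for large
$p$. Together with Theorems \ref{main} and \ref{every-prime}(a), this gives
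$|S(u\phi,p^s)|\le Cs^{n-1}p^{-\frac23\alpha s}$ for all $p$ and all $s\ge1$. The
Chinese remainder theorem and the divisor bound yield the estimate for general
$N$. The singular series $\sum_N\sum_uS(u\phi,N)$ is then dominated by a multiple
of $\sum_NN^{1-\frac23\alpha+\varepsilon}$.
\end{proof}

\section{Proof of Theorem \ref{basic}}\label{proof-basic}

The geometric input is the following inequality, which we prove in Section
\ref{proof-hessian}.

\begin{theorem}\label{hessian}
Let $\phi\in\C[X_1,\dots,X_n]$ be non-constant, and let $v$ be a divisorial
valuation with $v(J)\ge1$. Suppose that $\alpha\le\alpha_x(\phi)$ for some point
$x$ of the centre of $v$. Then for $0\le r\le n$,
\begin{equation}\label{hessian-inequality}
A(v)+v(M_r)\ \ge\ r\,v(J)+\bigl(\alpha-\tfrac r2\bigr)_+\bigl(v(J)+1\bigr).
\end{equation}
\end{theorem}

The case $r=0$ is closely related to a question of Kim \cite{Kim}, studied by
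Musta\c t\u a in \cite{Mustata}. That case controls only the measure of $\cC_j$,
which would lead to the exponent $\alpha/2$. It is the minors of the Hessian that
allow us to pass from $\cC_j$ to $\cN_{a,j}$.

\subsection*{From the neighbourhood to the nearly critical set}
For $x\in\cO^n$, let $\Delta(x)$ be the index in $\cO^n$ of the lattice
$\{y:H(x)y\equiv0\bmod\varpi^{j-a}\}$. The Smith normal form of $H(x)$ shows that
\[
\Delta(x)\ =\ \max_{0\le r\le n}q^{r(j-a)}\|M_r(x)\| .
\]
Consider a ball $x_0+\varpi^a\cO^n$ with $x_0\in\cC_j$. Since $j\le2a$, the
function $\Delta$ is constant on it, and
\[
\nabla\phi(x_0+\varpi^ay)\ \equiv\ \varpi^aH(x_0)y\pmod{\varpi^j}.
\]
Thus $\cC_j$ fills exactly the proportion $1/\Delta(x_0)$ of the ball. Summing
over the balls, we obtain
\begin{equation}\label{tube-integral}
|\cN_{a,j}|\ =\ \int_{\cC_j}\Delta(x)\,dx\ \le\
\sum_{r=0}^nq^{r(j-a)}\int_{\cC_j}\|M_r(x)\|\,dx .
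\end{equation}

We claim that
\begin{equation}\label{minor-integral}
\int_{\cC_j}\|M_r(x)\|\,dx\ \lesssim\ j^{\,n-1}q^{-e_r(j)},\qquad
e_r(j):=rj+\bigl(\alpha-\tfrac r2\bigr)_+(j+1).
\end{equation}
This implies the theorem. Indeed
\[
e_r(j)-r(j-a)\ =\ \tfrac r2\cdot2a+\bigl(\alpha-\tfrac r2\bigr)_+(j+1)
\ \ge\ \alpha\min(2a,j+1),
\]
and we insert this in \eqref{tube-integral}.

\subsection*{A monomial sum}
To prove \eqref{minor-integral} we may assume that $M_r\ne0$. Choose a log
resolution $h:Y\to\A^n$, over $\Q$ in setting (U) and over $K$ in setting (F), on
which $J$ and $M_r$ become monomial. In setting (U) we also make the ideal of $W$
monomial, unless that ideal is zero. Let $E_i$ be the components of the resulting
simple normal crossing divisor, which contains the exceptional locus. Put
\[
\nu_i=A(\ord_{E_i}),\qquad j_i=\ord_{E_i}(J),\qquad m_i=\ord_{E_i}(M_r).
\]

Call a set $I$ of indices \emph{admissible} if, over $\C$, the image of some
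component of $E_I=\bigcap_{i\in I}E_i$ contains a point $x$ with
$\alpha_x(\phi)\ge\alpha$. In particular $\#I\le n$. For such $I$ and for $j\ge1$,
define
\[
\Sigma_I(j)\ :=\sum_{\substack{l\in\Z_{\ge1}^I\\ \sum l_ij_i\ge j}}
q^{-\sum l_i(\nu_i+m_i)} .
\]
Theorem \ref{hessian}, applied to the monomial valuation with weights $l_i$,
shows that every term satisfies $\sum l_i(\nu_i+m_i)\ge e_r(j)$. The coefficients
$\nu_i+m_i$ are positive integers, so each value $m$ of this linear form is taken
at most $m^{n-1}$ times. Hence
\begin{equation}\label{monomial-sum}
\Sigma_I(j)\ \le\ \sum_{m\ge e_r(j)}m^{n-1}q^{-m}\ \lesssim\
j^{\,n-1}q^{-e_r(j)},
\end{equation}
with a constant independent of $q$.

\subsection*{The uniform setting}
For all but finitely many $p$ the resolution has good reduction
\cite{Denef-degree}. That is, $Y$ spreads out to a smooth $\Z_p$-scheme, proper
over $\A^n_{\Z_p}$, the $E_i$ have relative normal crossings, and the monomial
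factorisations of our ideals and of the Jacobian persist. We may also assume that
$E_I$ is empty modulo $p$ whenever it is empty over $\Q$.

Let $\bar y\in Y(\F_p)$ lie over $W(\F_p)$, and let $I$ index the divisors through
$\bar y$. Then $I$ is admissible. This is clear if the ideal of $W$ is zero.
Otherwise some $E_i$ with $i\in I$ occurs in the pull-back of that ideal, so that
$h(E_I)\subseteq W$.

Local coordinates identify the points of $Y(\Z_p)$ above $\bar y$ with
$(p\Z_p)^n$. In these coordinates,
\begin{equation}\label{chart}
|\nabla\phi|=\prod_{i\in I}|y_i|^{j_i},\qquad
\|M_r\|=\prod_{i\in I}|y_i|^{m_i},\qquad
dx=\prod_{i\in I}|y_i|^{\nu_i-1}\,dy .
\end{equation}
Splitting according to $l_i=\ord y_i$, we see that $\bar y$ contributes at most
$p^{-(n-\#I)}\Sigma_I(j)$ to the integral. Since
$\#E_I(\F_p)\lesssim p^{\,n-\#I}$, the claim \eqref{minor-integral} follows from
\eqref{monomial-sum}.

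\subsection*{The fixed field}
In setting (F), the set $h^{-1}(\cO^n)\subseteq Y(K)$ is compact. Cover it by
finitely many charts $(\varpi\cO)^n$, each centred at one of its points $y$, in
which \eqref{chart} holds up to constant factors. Here $I$ indexes the divisors
through $y$, and it is admissible because $h(y)\in\cO^n$. For a constant $c_0$ and
all $j>c_0$, the chart contributes $\lesssim\Sigma_I(j-c_0)$. As
$e_r(j)-e_r(j-c_0)$ is constant, \eqref{monomial-sum} again gives
\eqref{minor-integral}. The remaining values of $j$ are absorbed in the constant.

This completes the proof of Theorem \ref{basic}, granted Theorem \ref{hessian}.

\section{Proof of Theorem \ref{hessian}}\label{proof-hessian}

We first state the volume bound for polydiscs described in the Introduction. The
variable $t$ is a small parameter, $F(\cdot,t)$ is a perturbation of $f$, and
$\Phi(\cdot,t)$ parametrises the polydisc. We write $(y)$ for the ideal generated
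by the coordinates $y_i$.

\begin{proposition}\label{polydisc}
Let $F:(\C^n\times\C,0)\to(\C,0)$ and $\Phi:(\C^m\times\C,0)\to(\C^n,0)$ be
algebraic germs. Suppose that $f=F(\cdot,0)$ is non-constant with a critical point
at $0$, and that
\[
F(\Phi(y,t),t)\ \in\ t^N(y)^2
\]
for some $N\ge1$. Then every $n\times n$ minor of the matrix $\partial_y\Phi(0,t)$
vanishes at $t=0$ to order at least $\alpha_0(f)N$.
\end{proposition}

The proof is given in Section \ref{koszul}. We now deduce Theorem \ref{hessian}.
If \eqref{hessian-inequality} holds for $v$, then it holds for positive integer
multiples of $v$. We may therefore assume that $v=\ord_P$ for a prime divisor $P$
on a smooth model $h:Y\to\C^n$. Put $j=v(J)$ and let $\Gamma$ be the centre of
$v$. It consists of critical points, so $\phi$ is constant on $\Gamma$. Let $f$ be
$\phi$ minus this constant.

\subsection{The logarithmic Jacobian matrix}
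Near a general point $y_0\in P$, choose algebraic coordinates
$(t,y_2,\dots,y_n)$ centred at $y_0$ with $P=\{t=0\}$. Put
\[
T\ :=\ \bigl(t\,\partial_th,\ \partial_{y_2}h,\ \dots,\ \partial_{y_n}h\bigr).
\]
This matrix represents the bundle map $T_Y(-\log P)\to h^*T_{\C^n}$. Its ideals of
minors therefore do not depend on the coordinates used on either side. Since $y_0$
is general, the ideal of $i\times i$ minors is $(t^{\delta_i})$ for some integer
$\delta_i\ge0$. We have $\delta_0=0$ and $\delta_n=A(v)$.

The matrix $(H\circ h)\,T$ is the logarithmic Jacobian matrix of
$\nabla\phi\circ h$, so its entries are divisible by $t^j$. Fix an $r\times r$
minor $\mu$ of $H$. Form an $n\times n$ matrix $Q$ from the $r$ rows of $H$ used
in $\mu$ and the $n-r$ coordinate rows whose indices are not columns of $\mu$.
Then $\det Q=\pm\mu$. The product $(Q\circ h)\,T$ has $r$ rows divisible by $t^j$,
and its other rows are rows of $T$. Laplace expansion gives
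\begin{equation}\label{laplace}
A(v)+v(M_r)\ \ge\ rj+\delta_{n-r}.
\end{equation}
As $\delta_{n-r}\ge0$, it remains to prove that
\begin{equation}\label{delta-bound}
\delta_{n-r}\ \ge\ \bigl(\alpha-\tfrac r2\bigr)(j+1).
\end{equation}

\subsection{Coordinates adapted to the centre}
Let $x_0=h(y_0)$. Because $y_0$ is general, $\Gamma$ is smooth at $x_0$, the map
$P\to\Gamma$ is submersive at $y_0$, and $\alpha_{x_0}(\phi)\ge\alpha$ by (M1).
From now on we use algebraic coordinates $x=(z,u)$ centred at $x_0$ in which
$\Gamma=\{z=0\}$. We claim that
\begin{equation}\label{orders}
z\circ h\in(t),\qquad \partial_zf\circ h\in(t^j),\qquad
f\circ h\in(t^{j+1}),\qquad \partial_uf\circ h\in(t^{j+1}).
\end{equation}
The first two statements hold by definition. The third holds because $f\circ h$
vanishes on $P$ and $\partial_t(f\circ h)\in(t^j)$. For the fourth, write
\[
\partial_{y_i}(f\circ h)\ =\ (\partial_zf\circ h)\cdot\partial_{y_i}(z\circ h)
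+(\partial_uf\circ h)\cdot\partial_{y_i}(u\circ h),\qquad 2\le i\le n .
\]
The left side and the first term on the right lie in $(t^{j+1})$. The matrix
$\partial_y(u\circ h)$ has full rank $\dim\Gamma$ at $y_0$, and the claim follows.

\subsection{The polydisc}
Introduce a parameter $\tau$ and variables $y=(y_1,\dots,y_n)$ and $y'\in\C^n$.
Define
\begin{align*}
\Phi(y,y',\tau)\ &:=\ h\bigl(\tau^2(1+y_1),y_2,\dots,y_n\bigr)+\tau^{j+1}y',\\
\gamma(\tau)\ &:=\ \Phi(0,0,\tau),\\
F(x,\tau)\ &:=\ f(x)-f(\gamma(\tau))
-\nabla f(\gamma(\tau))\cdot(x-\gamma(\tau)).
\end{align*}
These germs are algebraic, and $F(x,0)=f(x)$. The first term of $\Phi$ sweeps out
a polydisc on which the gradient is small, and the second term thickens it. The
linear perturbation in $F$ creates a critical point at $\gamma(\tau)$.

We check that $F(\Phi,\tau)$ is divisible by $\tau^{2j+2}$. By Taylor's formula,
\[
f(\Phi)\ \equiv\ f(h)+\tau^{j+1}\nabla f(h)\cdot y'\pmod{\tau^{2j+2}},
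\]
where $h$ is evaluated as in the definition of $\Phi$. By \eqref{orders} the two
terms are divisible by $\tau^{2j+2}$ and $\tau^{3j+1}$ respectively, and
$3j+1\ge2j+2$. In particular $f(\gamma)\in(\tau^{2j+2})$. In the linear term of
$F$ we have $\partial_uf(\gamma)\in(\tau^{2j+2})$ and
$\partial_zf(\gamma)\in(\tau^{2j})$, while the $z$-components of $\Phi-\gamma$ are
divisible by $\tau^2$. This proves the divisibility.

For each $\tau$, the function $F(\cdot,\tau)$ vanishes to second order at
$\gamma(\tau)$. Hence $F(\Phi,\tau)\in\tau^{2j+2}(y,y')^2$, and Proposition
\ref{polydisc} applies with $N=2j+2$. The Jacobian matrix of $\Phi$ at $y=y'=0$ is
the $n\times2n$ matrix
\[
\bigl(\,T(\tau^2,0)\ \big|\ \tau^{j+1}{\rm Id}\,\bigr).
\]
Up to sign, its maximal minors include $\tau^{r(j+1)}$ times every minor of
$T(\tau^2,0)$ of size $n-r$. We conclude that
\[
2\delta_{n-r}+r(j+1)\ \ge\ \alpha(2j+2),
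\]
which is \eqref{delta-bound}. This proves Theorem \ref{hessian}.

\section{The Koszul complex and the proof of Proposition \ref{polydisc}}
\label{koszul}

In this section $X$ is a smooth irreducible affine variety of dimension $n$, and
$f\in\cO(X)$ is non-constant. We assume that $f$ has critical points, and that
they all lie on $Z=\{f=0\}$. We fix an integer $k\ge0$ and a rational
$\beta\in(0,1)$ such that $\alpha_x(f)>k+\beta$ for all $x\in Z$. If $k\ge1$, then
$Z$ is reduced by (M1). Proposition \ref{polydisc} will follow from the next
statement.

\begin{proposition}\label{pullback}
Let $V$ be a smooth irreducible affine variety of dimension $n$, and let
$\Psi:V\to X$ be a morphism. Suppose that $f\circ\Psi=t^NG$ with $t,G\in\cO(V)$
and $N\ge1$, and put $\theta=NG\,dt+t\,dG$. Then for every
$\omega\in\Omega^n(X)$,
\[
\Psi^*\omega\ \in\ t^{\lfloor\beta N\rfloor+k(N-1)}\,\Omega^n(V)
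\ +\ \theta\wedge\Omega^{n-1}(V).
\]
\end{proposition}

The idea is to represent $\omega$, up to a Koszul coboundary, by a cocycle on a
log resolution which vanishes to high order along $Z$. Such a representation can
then be pulled back by any map.

\subsection{Two truncations of the Koszul complex}
For a $1$-form $\eta$ on a smooth variety $T$, consider the complexes
\[
L(T,\eta)=[\cO_T\to\Omega^1_T\to\dots\to\Omega^k_T],\qquad
U(T,\eta)=[\Omega^{n-k}_T\to\dots\to\Omega^n_T].
\]
The differential is $\eta\wedge{}$, and $\Omega^i_T$ sits in degree $i$. Put
$\cA(T,\eta)=\mathbb H^n(T,U(T,\eta))$. These groups are contravariant under
pull-back of forms. When $T$ maps to $X$ and $\eta$ is the pull-back of $df$, we
omit $\eta$ from the notation. If $T$ is affine of dimension $n$, then
\begin{equation}\label{affine}
\cA(T,\eta)\ =\ \Omega^n(T)\big/\eta\wedge\Omega^{n-1}(T)
\end{equation}
for $k\ge1$, and $\cA(T,\eta)=\Omega^n(T)$ for $k=0$.

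When $\dim T=n$, the wedge product identifies $U(T,\eta)$ with
$\mathcal Hom(L(T,\eta),\Omega^n_T)[-n]$, up to signs depending only on the
degree. Let $\mu:T'\to T$ be a projective birational morphism of smooth varieties
of dimension $n$. The Grothendieck dual of the pull-back
$L(T,\eta)\to R\mu_*L(T',\mu^*\eta)$ is a \emph{trace} map
\[
\mu_*:\ R\mu_*U(T',\mu^*\eta)\ \longrightarrow\ U(T,\eta).
\]
On the subcomplex of $n$-forms it is the usual trace. Hence, if $T$ is affine,
$\mu_*\mu^*$ is the identity on $\cA(T,\eta)$.

\subsection{A logarithmic complex}
Fix a log resolution $\pi:Y\to X$ of $(X,Z)$ which is a composite of blow-ups
along smooth centres lying over $Z$. If $k\ge1$, we take the centres over
$Z_{\rm sing}$. Put $D=\pi^*Z$, $E=D_{\rm red}$ and $B=\lfloor\beta D\rfloor$. For
$0\le i\le k$, define
\[
L_{\log}^i=\Omega^i_Y(\log E)\bigl(B+(k-i)D\bigr),\qquad
U_{\log}^{n-i}=\Omega^{n-i}_Y(\log E)\bigl(-E-B-(k-i)D\bigr).
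\]
Since $df=f\,d\log f$, these are complexes under $df\wedge{}$. They are dual to
one another, and the inclusion $U_{\log}\subseteq U(Y)$ is dual to the inclusion
$L(Y)\subseteq L_{\log}$.

\begin{lemma}\label{quasi-iso}
If $k\ge1$, the pull-back $L(X)\to R\pi_*L_{\log}$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
The section $d\log f$ of $\Omega^1_Y(\log E)$ vanishes nowhere. Hence $L_{\log}$
has cohomology only in degree $k$, where it is a locally free sheaf $\mathcal G$.
So $R\pi_*L_{\log}\simeq R\pi_*\mathcal G[-k]$. By Theorem \ref{ChM-theorem} and
the projection formula, the terms of $L_{\log}$ have no higher direct images, so
$R\pi_*L_{\log}$ has no cohomology above degree $k$. Therefore
$R\pi_*L_{\log}\simeq\pi_*\mathcal G[-k]$.

By the same theorem, the zero set $Z_{\rm sing}$ of $df$ has codimension at least
$2k+1\ge k+2$ in $X$. The full Koszul complex $(\Omega_X^\bullet,df\wedge{})$ is
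thus exact in degrees at most $k+1$. It follows that
$L(X)\simeq\mathcal F[-k]$, where
\[
\mathcal F\ =\ \Omega^k_X\big/df\wedge\Omega^{k-1}_X\ \cong\
\ker\bigl(\Omega^{k+1}_X\to\Omega^{k+2}_X\bigr)
\]
is reflexive.

Over $X\setminus Z_{\rm sing}$ the map $\pi$ is an isomorphism, $B=0$, and $f$ is
one of a system of local coordinates. There both $\mathcal F$ and $\mathcal G$ are
free on the $k$-fold wedge products of the differentials of the other coordinates.
So $\mathcal F\to\pi_*\mathcal G$ maps a reflexive sheaf to a torsion-free sheaf
and is an isomorphism outside codimension two. Such a map is an isomorphism.
\end{proof}

\subsection{Descent along blow-ups}
Let $T$ be a smooth variety over $X$. We say that $\kappa\in\cA(T)$ is \emph{null
along $Z$} if $g^*\kappa=0$ for every morphism $g:T'\to T$ from a smooth
irreducible variety on which $f$ vanishes identically.

\begin{lemma}\label{descent}
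Let $b:\widetilde T\to T$ be the blow-up of a smooth centre $R$ on which $f$
vanishes. If $\kappa\in\cA(\widetilde T)$ is null along $Z$, then
$\kappa=b^*\kappa_0$ for some $\kappa_0\in\cA(T)$ which is null along $Z$.
\end{lemma}

\begin{proof}
Let $\widetilde R$ be the exceptional divisor. For every $i$, the natural maps give
a distinguished triangle
\[
\Omega^i_T\ \to\ Rb_*\Omega^i_{\widetilde T}\oplus\Omega^i_R\ \to\
Rb_*\Omega^i_{\widetilde R}\ \xrightarrow{+1}\ ;
\]
see \cite[Proposition 3.3]{GN}. Pull-back commutes with $df\wedge{}$. Using
Godement resolutions and filtering by degree, we obtain the same triangle for the
complexes $U$. Hence the sequence
\[
\cA(T)\ \to\ \cA(\widetilde T)\oplus\cA(R)\ \to\ \cA(\widetilde R)
\]
is exact. As $\kappa$ vanishes on $\widetilde R$, there is $\kappa_0\in\cA(T)$
with $b^*\kappa_0=\kappa$ and $\kappa_0|_R=0$.

Let $g:T'\to T$ be as in the definition. If $g(T')\subseteq R$, then
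$g^*\kappa_0=0$. Otherwise choose a projective birational morphism
$\rho:T''\to T'$, with $T''$ smooth, such that $g\rho$ lifts to $\widetilde T$.
Then $\rho^*g^*\kappa_0=0$, because $\kappa$ is null along $Z$. The differential of
$U(T')$ is zero, and each map $\Omega^i_{T'}\to R\rho_*\Omega^i_{T''}$ is split by
the trace. So $\rho^*$ is injective on $\cA(T')$, and $g^*\kappa_0=0$.
\end{proof}

\begin{lemma}\label{representative}
For every $\omega\in\Omega^n(X)$, the class $\pi^*[\omega]\in\cA(Y)$ lies in the
image of $\mathbb H^n(Y,U_{\log})$.
\end{lemma}

\begin{proof}
If $k=0$, the assertion is that $\pi^*\omega$ is a section of $\Omega^n_Y(-B)$.
This holds because the log canonical threshold of $f$ exceeds $\beta$.

Let $k\ge1$. Dualising Lemma \ref{quasi-iso}, we find that the composite
\[
R\pi_*U_{\log}\ \to\ R\pi_*U(Y)\ \xrightarrow{\ \pi_*\ }\ U(X)
\]
is a quasi-isomorphism. So there is a class $\kappa\in\cA(Y)$, coming from
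$\mathbb H^n(Y,U_{\log})$, with $\pi_*\kappa=[\omega]$. Sections of
$\Omega^i_Y(\log E)(-E)$ restrict to zero on each component of $E$, so $\kappa$ is
null along $Z$. Applying Lemma \ref{descent} to each blow-up in turn, we get
$\kappa=\pi^*\kappa_0$ with $\kappa_0\in\cA(X)$. Finally
$\kappa_0=\pi_*\pi^*\kappa_0=[\omega]$.
\end{proof}

\subsection{Proof of Proposition \ref{pullback}}
We may assume that $\Psi$ is dominant, since otherwise $\Psi^*\omega=0$. Choose a
projective birational morphism $\mu:V'\to V$, with $V'$ smooth, and a morphism
$\Psi':V'\to Y$ with $\pi\Psi'=\Psi\mu$. We use the letters $t$ and $\theta$ on
$V'$ as well. Put
\[
a_i\ :=\ \lfloor\beta N\rfloor+(k-i)(N-1),\qquad 0\le i\le k .
\]
We have $d(f\circ\Psi)=t^{N-1}\theta$. Multiplication by $t^{a_i}$ in degree $n-i$
therefore defines injective maps of complexes
\[
\iota:U(V,\theta)\to U(V),\qquad \iota':U(V',\theta)\to U(V').
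\]
These are dual to multiplication by $t^{a_i}$ in degree $i$ on the complexes $L$,
which commutes with pull-back by $\mu$. Hence $\mu_*\iota'=\iota\,\mu_*$.

We claim that $\Psi'$ pulls $U_{\log}$ back into the image of $\iota'$. Let
$\xi$ be a local section of $U_{\log}^{n-i}$. Since $\Psi'^*\xi$ is regular, it
suffices to check divisibility by $t^{a_i}$ along each prime divisor $P\subset V'$
on which $t$ vanishes. Such a divisor maps into $E$. The divisor $E+B-\beta D$ has
a positive coefficient on every component of $E$, and so
\[
\ord_P\Psi'^*(E+B)\ >\ \beta\,\ord_P(f\circ\pi\circ\Psi')\ \ge\
\lfloor\beta N\rfloor\,\ord_Pt .
\]
The outer terms are integers, so they differ by at least $1$. A logarithmic form
pulls back to a form with at most a simple pole along $P$. Hence
\[
\ord_P\Psi'^*\xi\ \ge\ \bigl(\lfloor\beta N\rfloor+(k-i)N\bigr)\ord_Pt
\ \ge\ a_i\ord_Pt,
\]
which proves the claim.

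By Lemma \ref{representative} and the claim,
$\mu^*\Psi^*[\omega]=\Psi'^*\pi^*[\omega]$ equals $\iota'(\kappa')$ for some
$\kappa'\in\cA(V',\theta)$. Taking traces, we get
$\Psi^*[\omega]=\iota(\mu_*\kappa')$. In view of \eqref{affine}, this says that
\[
\Psi^*\omega\ \in\ t^{a_0}\,\Omega^n(V)+t^{N-1}\theta\wedge\Omega^{n-1}(V),
\]
and Proposition \ref{pullback} follows.

\subsection{Proof of Proposition \ref{polydisc}}
Fix a minor. Setting the variables $y_i$ that it does not involve equal to zero,
we may assume that $m=n$. Let $A$ be the order of $\det\partial_y\Phi(0,t)$ at
$t=0$; we may assume that $A$ is finite. Choose an integer $k\ge0$ and a rational
$\beta\in(0,1)$ with $k+\beta<\alpha_0(f)$. For an integer $d\ge2$, put
\[
F_d(x,t)=F(x,t^d),\qquad \Psi_d(y,t)=\bigl(\Phi(y,t^d),t\bigr).
\]
Then $F_d\circ\Psi_d=t^{dN}G_d$ with $G_d\in(y)^2$. The function $F_d$ has a
critical point at the origin and restricts to $f$ on $t=0$. By (M2),
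$\alpha_0(F_d)>k+\beta$.

By (M1), $F_d$ satisfies the standing assumptions of this section, in dimension
$n+1$, on a small affine \'etale neighbourhood $X$ of the origin. Choose an affine
\'etale neighbourhood $V$ of the origin on which $G_d$ is regular and $\Psi_d$
defines a morphism to $X$. Apply Proposition \ref{pullback} with
$\omega=dx_1\wedge\dots\wedge dx_n\wedge dt$.

Both $G_d$ and $dG_d$ vanish at every point of the curve $y=0$, and hence so does
$\theta$. Along that curve the Jacobian of $\Psi_d$ is
$\det\partial_y\Phi(0,t^d)$, which has order $dA$. Therefore
\[
dA\ \ge\ \lfloor\beta dN\rfloor+k(dN-1).
\]
Dividing by $d$ and letting $d\to\infty$ gives $A\ge(k+\beta)N$. Since $k+\beta$
may be taken arbitrarily close to $\alpha_0(f)$, we conclude that
$A\ge\alpha_0(f)N$.

This proves Proposition \ref{polydisc}, and with it all the results of the paper.

\end{document}
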